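\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}

\title{Division rings with finitely generated multiplicative group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every countable division ring embeds in a division ring $D$ in which every nonzero element is a monomial in two fixed elements. In particular, in every characteristic there is an infinite division ring that is generated by two elements as a ring and whose multiplicative group is generated by two elements. This answers two long-standing questions. The centre of $D$ can be any countable field. As an application, we show that the universal division ring of fractions of an LV-algebra over a countable field is approximated by division rings that are quotients of the algebra.
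\end{abstract}

\section{Introduction}

Cohn's theory constructs a division ring from a ring by adjoining inverses of matrices. Khanh and Thanh \cite{KT} recently used it to decide which LV-algebras embed in a division ring, and showed that the resulting universal division rings are free fields. In commutative algebra the adjoined inverses cannot be dispensed with, since a field that is finitely generated as a ring is finite. The noncommutative analogue raises two old questions.

\begin{enumerate}
\item[(Q1)] Is there an infinite division ring that is finitely generated as a ring?
\item[(Q2)] Is there an infinite division ring whose multiplicative group is finitely generated?
\end{enumerate}

Question (Q1) is usually attributed to Latyshev; see \cite{S}. For (Q2) see \cite{AM,AKPR1} and \cite{AG}, where it is described as a famous open problem. A positive answer to (Q2) gives one to (Q1).

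\paragraph{Previous results.}
Cohn \cite{C71} embedded every countable division ring in one that is generated by two elements \emph{as a division ring}, that is, with inversion allowed. Amitsur \cite{Am} proved that a division algebra that is finitely generated as an algebra over an uncountable field is algebraic. Goodearl and Letzter \cite{GL} ruled out finite generation for many natural division algebras over arbitrary fields.

The answer to (Q2) is negative for division rings of finite dimension over the centre \cite{AM,MMY}, and for algebraic weakly locally finite division rings \cite{DBH}. Atkarskaya, Kanel-Belov, Plotkin and Rips \cite{AKPR1,AKPR2} developed a small cancellation theory for rings as a step towards examples.

The strongest positive result we know is OpenAI's recent solution of the Kurosh problem \cite{O}. It gives a countable division ring of characteristic zero that is algebraic and infinite-dimensional over its centre, and is generated by two elements as an algebra \emph{over that centre}. That statement gives finite generation neither over $\Z$ nor of the multiplicative group.

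\paragraph{New results.}
We answer both questions in every characteristic.

\begin{theorem}\label{thm:A}
Every countable division ring embeds in an infinite division ring $D$ containing two elements $p,q$ such that every nonzero element of $D$ is a product of copies of $p$ and $q$. In particular, $p$ and $q$ generate $D$ as a ring and $D^\times$ as a group.
\end{theorem}

Countability is necessary, and one generator would force commutativity. Theorem~\ref{thm:A} follows by taking $k$ to be the prime field in the next statement. Recall that an $n\times n$ matrix is \emph{full} if it is not the product of an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix.

\begin{theorem}\label{thm:B}
Let $k$ be a countable field and $D_0$ a countable division $k$-algebra. Let
\[
G=D_0*_k k\langle p^{\pm1},q^{\pm1}\rangle
\]
be the coproduct of $D_0$ and the group algebra of the free group on $p,q$. Let $\mathcal M$ be a finite set of full matrices over $G$. There is a homomorphism of $G$ onto a division $k$-algebra $D$ such that:
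\begin{enumerate}
\item[(i)] every nonzero element of $D$ is the image of a product of copies of $p$ and $q$;
\item[(ii)] $D$ has centre $k$ and is infinite-dimensional over $k$;
\item[(iii)] every matrix in $\mathcal M$ becomes invertible over $D$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:groups}
In each characteristic there are $2^{\aleph_0}$ pairwise nonisomorphic infinite division rings $D$ for which $D^\times$ has two generators. For these, all the groups $\GL_n(D)$ are finitely generated, and $D\rtimes D^\times$ is an infinite, finitely generated, split sharply $2$-transitive group.
\end{corollary}

The infinite finitely generated sharply $2$-transitive groups of Andr\'e and Guirardel \cite{AG} are not split.

\begin{corollary}\label{cor:LV}
Let $A$ be an LV-algebra over a countable field $k$ that embeds in a division ring, and let $\mathcal U$ be its universal division ring of fractions. Any finite set of matrices over $A$ that are invertible over $\mathcal U$ becomes invertible over some quotient $A/I$ which is an infinite-dimensional division algebra. In particular, $A$ is a subdirect product of division rings.
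\end{corollary}

Our division rings are not algebraic over their centres, so our results do not imply the theorem of \cite{O}. We do not use that theorem.

\paragraph{The method.}
We impose relations of the form
\[
t^na_n^{-1}t^{-n}b_n=t\,C_n\,t^{-1}.
\]
Here $a_n,b_n$ are group words in two letters, and the $C_n$ are polynomials in $t$ chosen to represent all nonzero elements, up to powers of $t$. The difficulty is to reach every element without collapsing the ring.

In Section~\ref{sec:residue} we keep only the constant terms of the $C_n$. We realize these truncated relations in a division ring $\Delta$ with an automorphism, and show that they present $\Delta$. In Section~\ref{sec:lift} we solve the full relations by successive approximation in a ring of power series with operator coefficients. In Section~\ref{sec:main} the presentation of $\Delta$ shows that every nonzero element of the resulting ring is a word.

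Using an infinite free family to absorb countably many conditions goes back to Higman, Neumann and Neumann \cite{HNN}, and for division rings to Cohn \cite{C71}. The overlapping amalgams of Section~\ref{sec:residue} are modelled on Magnus's treatment of one-relator groups.

\section{Preliminaries}

All rings are unital $k$-algebras and all homomorphisms are $k$-algebra homomorphisms. For a division algebra $H$ and a set $X$, write $H\langle X\rangle=H*_kk\langle X\rangle$. We use the following published results.

\begin{enumerate}
\item[(F1)] \cite[\S4.1]{C} For a set $\Sigma$ of square matrices over $R$ there is a universal homomorphism $R\to R_\Sigma$ inverting $\Sigma$. The ring $R_\Sigma$ is generated by the image of $R$ and the entries of the adjoined inverses. Homomorphisms out of $R_\Sigma$ that agree on $R$ are equal.

\item[(F2)] \cite[\S4.3]{C} Let $R\to K$ be a homomorphism whose image generates $K$ as a division ring, and let $\Sigma$ consist of all square matrices over $R$ that become invertible over $K$. Then $R_\Sigma$ is local, and the induced map $R_\Sigma\to K$ is onto, with kernel the maximal ideal. We call $R_\Sigma$ the \emph{local ring of $R$ at $K$}.

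\item[(F3)] \cite[Corollary~4.5.9]{C} If $R$ is a fir (free ideal ring), its localization $U(R)$ at all full matrices is a division ring containing $R$.

\item[(F4)] \cite[\S\S5.3--5.4]{C}, \cite{B} If $H$ is a division algebra, then $H\langle X\rangle$ is a fir, and so is $H*_kk[F]$ for a free group $F$. If $K,L$ are division algebras containing $H$, then $K*_HL$ is a fir.

\item[(F5)] (Lewin \cite{L}) Let $F$ be a free group with a two-sided invariant order. The division ring generated by $k[F]$ in the Malcev--Neumann ring $k((F))$ is $U(k[F])$.
\end{enumerate}

Write $H(X)=U(H\langle X\rangle)$ and $K\circ_HL=U(K*_HL)$. Two elementary remarks will be used repeatedly. A square matrix that becomes invertible over some division ring is full. A square matrix over a local ring is invertible if it is invertible over the residue division ring.

Let $H\subseteq K$ be division algebras. A family $X$ in $K$ is \emph{free over $H$} if the evaluation map $H\langle X\rangle\to K$ inverts all full matrices. Equivalently, it extends to an embedding $H(X)\to K$. If $s$ is free over $H$ and $c\in H^\times$, then $sc$ is free over $H$, because $s\mapsto sc$ defines an automorphism of $H\langle s\rangle$.

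\begin{lemma}\label{lem:free}
Let $K$ and $L$ be division algebras containing a division algebra $H$.
\begin{enumerate}
\item[(a)] If $X\sqcup Y\subseteq K$ is free over $H$, then $X$ is free over $H$ and $Y$ is free over $H(X)$.
\item[(b)] In $L(X)$, the family $X$ is free over $H$.
\item[(c)] If $X\subseteq K$ is free over $H$, then $X$ is free over $L$ in $K\circ_HL$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Form the iterated free field $W=H(X)(Y)$ abstractly, and let $O$ be the local ring of $H\langle X\sqcup Y\rangle$ at $W$. The matrices inverted in forming $O$ are full, so evaluation extends to $O\to K$. Full matrices over $H\langle X\rangle$ are invertible over $W$, hence over $O$. This gives $H(X)\to O$, and then $H(X)\langle Y\rangle\to O$. The last map lifts the inclusion into $W$, so it inverts all full matrices. Composing with $O\to K$ proves both assertions.

(b) There is a natural map $L\langle X\rangle\to H(X)\circ_HL$. A full matrix over $H\langle X\rangle$ is invertible over the target, so it is full over $L\langle X\rangle$.

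(c) By (b) we can form $W=K\circ_{H(X)}L(X)$, and there is a natural map $K*_HL\to W$. A full matrix over $L\langle X\rangle$ is invertible over $W$. Its image over $K*_HL$ is therefore full, and so is invertible over $K\circ_HL$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $V,W$ be left $k(X)$-modules, and let $g_x\in\Hom_k(V,W)$ be given for each $x\in X$. There is $\theta\in\Hom_k(V,W)$ with $\theta x-x\theta=g_x$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $x$ act on $W\oplus V$ by $(w,v)\mapsto(xw+g_xv,xv)$. This defines a homomorphism from $k\langle X\rangle$ to the ring of block upper triangular operators on $W\oplus V$. A full matrix is invertible on both diagonal blocks, so the homomorphism extends to $k(X)$. By (F1), its diagonal blocks are the given actions.

We obtain an exact sequence of $k(X)$-modules $0\to W\to W\oplus V\to V\to0$. It splits because $k(X)$ is a division ring. A splitting has the form $v\mapsto(\theta v,v)$, and its linearity says that $x\theta+g_x=\theta x$.
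\end{proof}

From now on $k$ and $D_0$ are as in Theorem~\ref{thm:B}. Put $E=D_0(x,y)$, a countable division algebra, and define
\[
a_n=y^{n-1}xy^{n-1}\quad(n\ge1),\qquad b_1=y,\qquad b_n=(x^{n-1}yx^{n-1})^{-1}\quad(n\ge2).
\]

\begin{lemma}\label{lem:ab}
Each of the families $(a_n)_{n\ge1}$ and $(b_n)_{n\ge1}$ is free over $k$ in $E$.
\end{lemma}

\begin{proof}
Let $X$ be a basis of an ordered free group $F'$. A full matrix over $k\langle X\rangle$ is full over $k[F']$, since $k[F']$ maps to $k(X)$. By (F5), $X$ is free over $k$ in $k((F'))$.

Apply this to the free group $F$ on $x,y$ and to its subgroups, with the induced orders. It shows that a basis of any subgroup of $F$ is free over $k$ in $k(x,y)$. By Lemma~\ref{lem:free}(b), $k(x,y)\subseteq E$.

Finally, no letter $x^{\pm1}$ cancels in a reduced product of the $a_n^{\pm1}$. Indeed, consecutive occurrences with opposite signs are separated by $y^{\pm(i-j)}$ with $i\ne j$. So the $a_n$ form a basis of a subgroup of $F$. The same holds for the $b_n$, by exchanging the roles of $x$ and $y$.
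\end{proof}

\section{The residue division ring}\label{sec:residue}

Fix $N$ with $2\le N\le\infty$. Call an integer $n$ \emph{active} if $n=1$ or $n\ge N$. The value $N=2$ suffices for Theorem~\ref{thm:A}; other values are used only for Theorem~\ref{thm:B}(iii).

Let $P$ be the coproduct over $k$ of copies $E_j$ of $E$, for $j\in\Z$. Let $\sigma$ be the automorphism that shifts $E_j$ to $E_{j+1}$. Identify $E$ with $E_0$, and put $P_n=E_0*_k\cdots*_kE_{n-1}$ and $P_0=k$.

\subsection{The construction}

We construct countable division algebras
\[
\Delta_0=k\subseteq\Delta_1=E\subseteq\Delta_2\subseteq\cdots
\]
and embeddings $\sigma\colon\Delta_{n-1}\to\Delta_n$, each extending the previous one. The division ring $\Delta_n$ will be generated by $E,\sigma E,\dots,\sigma^{n-1}E$, and the following will hold in $\Delta_n$:
\begin{equation}\label{eq:free}
(b_i)_{i\ge n}\text{ is free over }\sigma\Delta_{n-1},
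\qquad
(\sigma^{n-1}a_i)_{i\ge n}\text{ is free over }\Delta_{n-1}.
\end{equation}
For $n=1$ this is Lemma~\ref{lem:ab}.

Once $\Delta_n$ is defined, let $\Lambda_n$ be the local ring of $P_n$ at $\Delta_n$, with residue map $\pi\colon\Lambda_n\to\Delta_n$. It is countable. Inclusion and shift induce maps $\iota,\sigma\colon\Lambda_{n-1}\to\Lambda_n$, which commute with each other and are compatible with $\pi$. We usually omit $\iota$ from the notation, although we never assume that it is injective.

A polynomial $\lambda_0+\lambda_1t+\dots+\lambda_dt^d$ over $\Lambda_n$ is \emph{admissible} if $\pi(\lambda_0)\ne0$. When $\Lambda_n$ is constructed, we fix an enumeration of its admissible polynomials.

For each active $n$ we use an admissible polynomial $C_n$ over $\Lambda_{n-1}$. Set $C_1=1$. If $N$ is finite, set
\begin{equation}\label{eq:CN}
C_N=\sigma^{N-2}(y)\,\sigma^{N-3}(y)\cdots\sigma^0(y)\,x.
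\end{equation}
In that case also fix in advance a surjection $n\mapsto(l(n),e(n))$ from the integers $n>N$ onto the pairs of nonnegative integers, with $l(n)<n$. For $n>N$, let $C_n$ be the image of the $e(n)$-th admissible polynomial over $\Lambda_{l(n)}$. In all cases write $\gamma_n$ for the constant term of $C_n$, and put
\[
c_n=\pi(\gamma_n)\in\Delta_{n-1}^\times .
\]

Suppose $\Delta_n$ has been constructed, with $n\ge1$. If $n$ is active, let $H=\Delta_{n-1}(s)$ for a new variable $s$. By \eqref{eq:free} there are embeddings $f_-,f_+\colon H\to\Delta_n$ given, for $d\in\Delta_{n-1}$, by
\[
f_-(d)=\sigma(d),\quad f_-(s)=b_n,
\qquad
f_+(d)=d,\quad f_+(s)=\sigma^{n-1}(a_n)\,c_n .
\]
If $n$ is not active, let $H=\Delta_{n-1}$ and omit $s$ from these formulas.

Let $Q_n$ be the ring coproduct of two copies of $\Delta_n$ over $H$, where $H$ is embedded in the first copy by $f_-$ and in the second by $f_+$. Put $\Delta_{n+1}=U(Q_n)$. Identify $\Delta_n$ with the first copy, and let $\sigma\colon\Delta_n\to\Delta_{n+1}$ be the embedding of the second. The identity $\sigma f_+=f_-$ says that the new $\sigma$ extends the old one and, for active $n$, that
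\begin{equation}\label{eq:rel0}
\sigma^n(a_n)\,\sigma(c_n)=b_n .
\end{equation}

By Lemma~\ref{lem:free}(a), $(b_i)_{i>n}$ is free over $f_-(H)$ and $(\sigma^{n-1}a_i)_{i>n}$ is free over $f_+(H)$. Applying Lemma~\ref{lem:free}(c) to the first and second copies respectively gives \eqref{eq:free} for $n+1$. This completes the construction.

\subsection{A presentation}

For active $n$ put
\[
\rho_n=\sigma^n(a_n)\,\sigma(\gamma_n)-b_n\in\Lambda_{n+1}.
\]
In particular $\rho_1=\sigma(x)-y$.

\begin{lemma}\label{lem:pres}
For $n\ge1$, the kernel of $\pi\colon\Lambda_n\to\Delta_n$ is the ideal $I_n$ generated by the elements $\sigma^j(\rho_i)$ with $i$ active, $j\ge0$ and $i+j<n$.
\end{lemma}

\begin{proof}
By \eqref{eq:rel0}, $I_n\subseteq\ker\pi$. For $n=1$ we have $\Lambda_1=E=\Delta_1$.

Assume the lemma for $n$, and put $O=\Lambda_{n+1}/I_{n+1}$. This is a local ring with residue division ring $\Delta_{n+1}$. Both $\iota$ and $\sigma$ map $I_n$ into $I_{n+1}$. By induction they induce homomorphisms $g_-,g_+\colon\Delta_n\to O$, which lift the inclusion and $\sigma$ respectively.

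We claim that $g_-f_-=g_+f_+$. On $\Delta_{n-1}$ this follows from $\iota\sigma=\sigma\iota$ on $\Lambda_{n-1}$. If $n$ is active, the two maps agree on $s$ because $\rho_n\in I_{n+1}$. They then agree on $\Delta_{n-1}\langle s\rangle$, and hence on $H$ by (F1).

Thus $g_-$ and $g_+$ define a homomorphism $Q_n\to O$ lifting the inclusion $Q_n\subseteq\Delta_{n+1}$. Since $O$ is local, this homomorphism inverts all full matrices, and it extends to $g\colon\Delta_{n+1}\to O$. The map $g\pi$ agrees with the quotient map $\Lambda_{n+1}\to O$ on each of $E_0,\dots,E_n$. By (F1) the two maps are equal. Hence $\ker\pi\subseteq I_{n+1}$.
\end{proof}

The union of the $\Delta_n$ is a division algebra with an endomorphism $\sigma$. Let $\Delta$ be its direct limit along $\sigma$. Then $\sigma$ is an automorphism of $\Delta$, and every element of $\Delta$ is moved into some $\Delta_n$ by a power of $\sigma$.

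Let $\Lambda$ be the local ring of $P$ at $\Delta$, with residue map $\pi$ and maximal ideal $J$. The shift extends to an automorphism $\sigma$ of $\Lambda$, and there are natural maps $\Lambda_n\to\Lambda$. Form the skew Laurent polynomial ring $\Lambda[t^{\pm1};\sigma]$, in which $t\lambda=\sigma(\lambda)t$. We let $\sigma$ act on it coefficientwise, that is, by conjugation by $t$.

\begin{proposition}\label{prop:residue}
\leavevmode
\begin{enumerate}
\item[(a)] The ideal $J$ is generated by the $\sigma^j(\rho_n)$ with $j\in\Z$ and $n$ active.
\item[(b)] Suppose $N$ is finite. If the constant term of $C\in\Lambda[t;\sigma]$ is not in $J$, then $\sigma^j(C)=C_n$ for some $j\in\Z$ and some active $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (F1), a finite subset of $\Lambda$ is expressed using finitely many elements of $P$ and the inverses of finitely many matrices over $P$. A power of $\sigma$ therefore moves it into the image of some $\Lambda_l$. Since $\Delta_l\subseteq\Delta$, part (a) follows from Lemma~\ref{lem:pres}. Part (b) follows because every admissible polynomial over $\Lambda_l$ was used as some $C_n$.
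\end{proof}

\section{Solving the full relations}\label{sec:lift}

For active $n$ define
\[
r_n=\sigma^n(a_n)\,\sigma(C_n)-b_n\in\Lambda[t;\sigma].
\]
Then $r_n-\rho_n\in\Lambda[t;\sigma]\,t$. We now construct a homomorphism into a nonzero ring that kills all the $r_n$.

Let
\[
B=\prod_{j\ge0}\End_k(\Delta)\Big/\bigoplus_{j\ge0}\End_k(\Delta).
\]
The shift $(\sigma\theta)_j=\theta_{j+1}$ is an automorphism of this nonzero ring. Regard elements of $\Delta$ as operators on $\Delta$ by left multiplication, and embed $\Delta$ in $B$ by $d\mapsto(\sigma^j(d))_{j\ge0}$. This embedding commutes with $\sigma$. Let $R=B[[z;\sigma]]\subseteq B((z;\sigma))$ be the rings of skew power series and skew Laurent series, with $z\beta=\sigma(\beta)z$.

Given $u\in1+Rz$, put $T=uz$. Conjugation by $T$ preserves $R$ and induces $\sigma$ on $R/Rz=B$. Define
\[
\varphi_u\colon P\to R,\qquad \varphi_u(\sigma^je)=T^jeT^{-j}\quad(e\in E,\ j\in\Z).
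\]
Modulo $z$ this is the natural map $P\to\Delta\subseteq B$. A matrix over $R$ that is invertible modulo $z$ is invertible. Hence $\varphi_u$ extends to $\Lambda$, and $\varphi_u\equiv\pi\pmod z$. By (F1), $\varphi_u(\sigma\lambda)=T\varphi_u(\lambda)T^{-1}$ for all $\lambda\in\Lambda$. So $\varphi_u$ extends further to
\[
\varphi_u\colon\Lambda[t^{\pm1};\sigma]\to B((z;\sigma)),\qquad t\mapsto T .
\]
Applying (F1) to maps into $R/Rz^m$ shows that
\begin{equation}\label{eq:cont}
u\equiv u'\pmod{z^m}\quad\Longrightarrow\quad
\varphi_u\equiv\varphi_{u'}\pmod{z^m}\ \text{ on }\Lambda[t;\sigma].
\end{equation}

\begin{proposition}\label{prop:lift}
There is $u\in1+Rz$ with $\varphi_u(r_n)=0$ for every active $n$.
\end{proposition}

\begin{proof}
By \eqref{eq:rel0}, every $\varphi_u(r_n)$ vanishes modulo $z$, whatever $u$ is. Suppose that $m\ge1$ and that, for all active $n$,
\[
\varphi_u(r_n)\equiv\varepsilon_nz^m\pmod{z^{m+1}},\qquad\varepsilon_n\in B .
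\]
We will find $\theta\in B$ such that $u'=(1+\theta z^m)u$ satisfies $\varphi_{u'}(r_n)\equiv0\pmod{z^{m+1}}$ for all active $n$ simultaneously. Iterating gives a $z$-adically convergent sequence, and by \eqref{eq:cont} its limit proves the proposition.

\emph{Step 1: the linearized equations.} For $\lambda\in\Lambda$, let $\partial\lambda$ be the class of $\varphi_{u'}(\lambda)-\varphi_u(\lambda)$ in $Rz^m/Rz^{m+1}=Bz^m$. Then
\[
\partial(\lambda\mu)=(\partial\lambda)\,\pi(\mu)+\pi(\lambda)\,\partial\mu .
\]
Put $\xi_i=\sigma^i(\theta)z^m$. For $j\ge0$ we have
\[
(u'z)^j(uz)^{-j}\equiv1+\xi_0+\dots+\xi_{j-1}\pmod{z^{m+1}}.
\]
Writing $[\alpha,\beta]=\alpha\beta-\beta\alpha$, we obtain
\begin{equation}\label{eq:der}
\partial(\sigma^je)=[\xi_0+\dots+\xi_{j-1},\,\sigma^j(e)]\qquad(e\in E,\ j\ge0).
\end{equation}

The ring $\Lambda_n$ is generated by $E_0,\dots,E_{n-1}$ and entries of inverses of matrices $M$ over $P_n$. Also $\partial(M^{-1})=-\pi(M)^{-1}(\partial M)\pi(M)^{-1}$. By \eqref{eq:der}, if $\lambda$ lies in the image of $\Lambda_n$, then $\partial\lambda$ is a finite sum of terms
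\begin{equation}\label{eq:lower}
d\,\xi_i\,d'\qquad(0\le i\le n-2,\quad d,d'\in\Delta),
\end{equation}
where the data $i,d,d'$ depend only on $\lambda$ and not on $\theta$. This applies to $\lambda=\sigma(\gamma_n)$, since $\gamma_n\in\Lambda_{n-1}$. As $\partial b_n=0$, we get
\[
\partial\rho_n=[\xi_{n-1},\sigma^n(a_n)]\,\sigma(c_n)+\sum d\,\xi_i\,d',
\]
where the sum is finite and of the form \eqref{eq:lower}.

By \eqref{eq:cont}, replacing $u$ by $u'$ does not change the image of $r_n-\rho_n\in\Lambda[t;\sigma]\,t$ modulo $z^{m+1}$. So we must solve $\partial\rho_n=-\varepsilon_nz^m$ for all active $n$.

\emph{Step 2: solving them.} Choose a sequence $(\varepsilon_{n,j})_{j\ge0}$ representing $\varepsilon_n$. We look for a sequence $(\theta_l)_{l\ge0}$ representing $\theta$. Take the $j$-th coordinate of the coefficient of $z^m$, and put $l=j+n-1$. It suffices to satisfy, for all active $n$ and all $j\ge0$,
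\begin{equation}\label{eq:coord}
\bigl(\theta_l\,\sigma^{l+m+1}(a_n)-\sigma^{l+1}(a_n)\,\theta_l\bigr)\,\sigma^{j+m+1}(c_n)
=-\varepsilon_{n,j}-\sum\sigma^j(d)\,\theta_{j+i}\,\sigma^{j+m}(d').
\end{equation}
Every index $j+i$ on the right is smaller than $l$.

We choose the $\theta_l$ recursively. For fixed $l$ there is one equation \eqref{eq:coord} for each active $n\le l+1$, and its right side is already known. Since $c_n\ne0$, these equations have the form
\[
\theta_l\,\sigma^{l+m+1}(a_n)-\sigma^{l+1}(a_n)\,\theta_l=g_n
\]
with given $g_n\in\End_k(\Delta)$. By Lemma~\ref{lem:ab}, the $a_n$ that occur generate a free field over $k$. Let $V$ and $W$ be copies of $\Delta$ on which this free field acts through $\sigma^{l+m+1}$ and $\sigma^{l+1}$ respectively. Lemma~\ref{lem:linear} provides $\theta_l$.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}(i) and (ii)}\label{sec:main}

Let $N$ be finite. Take $u$ from Proposition~\ref{prop:lift}, write $\varphi=\varphi_u$ and $T=uz$, and define
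\[
D=\varphi\bigl(\Lambda[t^{\pm1};\sigma]\bigr)\subseteq B((z;\sigma)).
\]
This is a nonzero ring containing $E$, and hence $D_0$. The relations $\varphi(r_n)=0$ read
\begin{equation}\label{eq:word}
T\varphi(C_n)T^{-1}=T^na_n^{-1}T^{-n}b_n .
\end{equation}

\begin{lemma}\label{lem:lead}
Every nonzero $f\in D$ has the form $\varphi(C)T^i$, where $i\in\Z$ and $C\in\Lambda[t;\sigma]$ has constant term outside $J$.
\end{lemma}

\begin{proof}
Put $F_i=\varphi(\Lambda[t;\sigma]\,t^i)$. These additive groups decrease, and their union is $D$. Their intersection is zero, because $F_i\subseteq Rz^i$.

Since $\varphi(\sigma^jr_n)=T^j\varphi(r_n)T^{-j}=0$, we have
\[
\varphi(\sigma^j\rho_n)=\varphi\bigl(\sigma^j(\rho_n-r_n)\bigr)\in F_1 .
\]
The group $F_1$ is a $\varphi(\Lambda)$-bimodule, so Proposition~\ref{prop:residue}(a) gives $\varphi(J)\subseteq F_1$.

Choose the largest $i$ with $f\in F_i$, and write $f=\varphi(C)T^i$ with $C\in\Lambda[t;\sigma]$. If the constant term of $C$ were in $J$, then $\varphi(C)\in F_1$ and so $f\in F_{i+1}$, contrary to the choice of $i$.
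\end{proof}

\paragraph{Every nonzero element is a group word.}
Let $f=\varphi(C)T^i$ be as in Lemma~\ref{lem:lead}. By Proposition~\ref{prop:residue}(b), $\sigma^j(C)=C_n$ for some $j$ and $n$. By \eqref{eq:word},
\[
f=T^{\,n-j-1}\,a_n^{-1}\,T^{-n}\,b_n\,T^{\,i+j+1}.
\]
Thus $f$ lies in the group generated by the units $x,y,T$ of $D$. Hence \emph{$D$ is a division ring, and $D^\times$ is generated by $x,y,T$}.

\paragraph{Positive words in two letters suffice.}
For $n=1$, equation \eqref{eq:word} says $y=TxT^{-1}$. Put
\[
p=T,\qquad q=xT^{-1}=T^{-1}y .
\]
Then $x=qp$ and $y=pq$, so $p$ and $q$ generate $D^\times$ as a group. From \eqref{eq:CN},
\[
\varphi(C_N)=T^{N-1}(T^{-1}y)^{N-1}x=T^{N-1}q^NT .
\]
Equation \eqref{eq:word} for $n=N$ therefore becomes $p^Na_Nq^Nb_N^{-1}=1$, that is,
\[
p^N\,(pq)^{N-1}(qp)(pq)^{N-1}\,q^N\,(qp)^{N-1}(pq)(qp)^{N-1}=1 .
\]
Cyclic permutations of this relation express $p^{-1}$ and $q^{-1}$ as positive words in $p,q$. So every element of $D^\times$ is a positive word. The inclusion of $D_0$ and the units $p,q$ define a surjection $G\to D$, and (i) holds.

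\paragraph{The centre.}
The powers of $T$ have distinct orders in $z$, so they are linearly independent over $k$. Thus $D$ is infinite-dimensional.

By Lemma~\ref{lem:lead}, every nonzero $f\in D$ has leading term $dz^i$ with $d\in\Delta^\times$. Every $e\in\Delta^\times$ is the leading term of an element of $\varphi(\Lambda)$. Suppose $f$ is central. Comparing leading terms gives
\[
\sigma(d)=d,\qquad d\,\sigma^i(e)=e\,d\quad\text{for all }e\in\Delta .
\]
The first identity shows that $d\in\Delta_n$ for some $n\ge|i|$. By \eqref{eq:free}, the element $w=\sigma^n(a_{n+1})$ is free over $\Delta_n$.

If $i>0$, take $e=\sigma^{n-i}(a_{n+1})\in\Delta_n$. Then $w=d^{-1}ed\in\Delta_n$, which is impossible. Passing to $f^{-1}$ excludes $i<0$. So $i=0$ and $dw=wd$. The degree one part of $\Delta_n\langle w\rangle$ is $\Delta_n\otimes_k\Delta_n$, so $d\otimes1=1\otimes d$ and $d\in k$. Now $f-d$ is central and lies in $Rz$. Nonzero central elements have order zero, so $f=d$. This proves (ii), and with it Theorem~\ref{thm:A}. \qed

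\section{Proof of Theorem~\ref{thm:B}(iii)}

We show that any given full matrix $M$ over $G$ becomes invertible over $D$ for all sufficiently large $N$.

Write $\Delta^\infty$ and $\Lambda^\infty$ for the rings of Section~\ref{sec:residue} with $N=\infty$, when only $n=1$ is active. Let $\Omega\subseteq\Delta^\infty((t;\sigma))$ be the Ore division ring of fractions of $\Delta^\infty[t;\sigma]$. Map $G$ to $P[t^{\pm1};\sigma]$ by the inclusion $D_0\subseteq E_0$ and by $p\mapsto t$, $q\mapsto xt^{-1}$. This induces a map $G\to\Omega$ and, for finite $N$, the surjection $G\to D$ above.

\emph{Step 1: $M$ is invertible over $\Omega$.} The image of $G$ contains $D_0,x,y,t$, so it generates $\Omega$ as a division ring. Let $O$ be the local ring of $G$ at $\Omega$. We construct a section $\Omega\to O$ in stages. At each stage the map lifts the natural map to $\Omega$, so it inverts every matrix that is invertible over $\Omega$.

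The map $D_0\langle x,y\rangle\to O$ with $x\mapsto qp$ and $y\mapsto pq$ extends to $E$. Next, $\sigma^je\mapsto p^jep^{-j}$ defines a map $P\to O$, which extends to $\Lambda^\infty$. This map kills all $\sigma^j(\rho_1)$, so it factors through $\Delta^\infty$ by Proposition~\ref{prop:residue}(a). Finally, $t\mapsto p$ extends it to $\Delta^\infty[t;\sigma]$ and then to $\Omega$. The resulting map commutes with the maps from $G$.

The ring $G$ is a fir by (F4). The matrices inverted in forming $O$ are full, so $O$ maps to $U(G)$. We obtain an embedding of division rings $\Omega\to U(G)$ compatible with $G$. Since $M$ is invertible over $U(G)$, it is invertible over $\Omega$.

\emph{Step 2: passage to finite $N$.} Truncate the Laurent expansion of $M^{-1}$ at a sufficiently high power of $t$, and lift coefficients to $\Lambda^\infty$. By Proposition~\ref{prop:residue}(a), we obtain matrices $M'$ over $\Lambda^\infty[t^{\pm1};\sigma]$ and $M''$ over $\Lambda^\infty[t;\sigma]$ such that
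\begin{equation}\label{eq:approx}
MM'\equiv I+M''t
\end{equation}
modulo the ideal of $\Lambda^\infty[t^{\pm1};\sigma]$ generated by $\rho_1$.

The ring $\Lambda^\infty$ is the direct limit of the localizations $P_\Theta$, where $\Theta$ runs over finite unions of $\sigma$-orbits of matrices invertible over $\Delta^\infty$. Hence $M'$, $M''$ and the congruence \eqref{eq:approx} lift to $P_\Theta[t^{\pm1};\sigma]$ for one such $\Theta$.

Let $N$ be so large that each orbit in $\Theta$ contains a matrix over $P_N$. The constructions with parameters $N$ and $\infty$ coincide up to and including $\Delta_N$. So all matrices in $\Theta$ are invertible over the division ring $\Delta$ built with parameter $N$. We obtain homomorphisms
\[
P_\Theta[t^{\pm1};\sigma]\to\Lambda[t^{\pm1};\sigma]\to D
\]
whose composite kills $\rho_1=r_1$. By \eqref{eq:approx}, the image of $MM'$ is a matrix over $R$ congruent to $I$ modulo $z$, and so is invertible over $R$. Therefore no nonzero row over $D$ annihilates the image of $M$. As $D$ is a division ring, this image is invertible.

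Since $\mathcal M$ is finite, one $N$ works for all its members. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Each prime field has $2^{\aleph_0}$ pairwise nonisomorphic algebraic extensions. By Theorem~\ref{thm:B}, each is the centre of an infinite division ring $D$ for which $D^\times$ has two generators.

For $n\ge2$, the group $\GL_n(D)$ is generated by the invertible diagonal matrices, the permutation matrices and the elementary matrix $e_{12}(1)$. The affine group $D\rtimes D^\times$ acts sharply $2$-transitively on $D$, and it is generated by $D^\times$ and the translation by $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LV}]
We use the following description from \cite[Theorems~1--3 and Lemma~2]{KT}. For some $n\ge2$, the algebra $A$ is presented by the entries of two mutually inverse $n\times n$ matrices $\mathsf X,\mathsf Y$ with prescribed zero entries. Over $\mathcal U$ there is a factorization
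\[
\mathsf X=\mathsf L\operatorname{diag}(p_1,\dots,p_n)\mathsf V^{-1},
\qquad
\mathsf Y=\mathsf V\operatorname{diag}(p_1,\dots,p_n)^{-1}\mathsf L^{-1},
\]
with $\mathsf L$ lower and $\mathsf V$ upper unitriangular. The $p_j$ and the nonzero off-diagonal entries of $\mathsf L$ and $\mathsf V$ form a family that is free over $k$ and generates $\mathcal U$. As checked in the proof of \cite[Theorem~3]{KT}, the defining relations of $A$ follow formally from these formulas and the zero patterns of $\mathsf L$ and $\mathsf V$.

Let $D_0\subseteq\mathcal U$ be the division subalgebra generated by all these free generators except $p_1$ and $p_n$, and form $G$. The formulas, with $p$ in place of $p_1$ and $q^{-1}$ in place of $p_n$, define a homomorphism $A\to G$. It sends $\mathsf X_{11}$ to $p$ and $\mathsf Y_{nn}$ to $q$. Its composite with the map $G\to\mathcal U$ given by $p\mapsto p_1$ and $q\mapsto p_n^{-1}$ is the inclusion of $A$.

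The given matrices are invertible over $\mathcal U$, so their images over $G$ are full. Theorem~\ref{thm:B} gives a map $G\to D$ that inverts them. The composite $A\to D$ is onto, because its image contains $p$ and $q$. Applying this to $1\times1$ matrices shows that every nonzero element of $A$ survives in a quotient division ring, which is the last assertion.
\end{proof}

Our construction uses infinitely many relations. We do not know whether an infinite division ring can be finitely presented as a ring.

\end{document}
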